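\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hD}{\widehat D}
\newcommand{\ser}{\langle\!\langle\partial\rangle\!\rangle}

\begin{document}

\title{Newton polygons of curves of large $p$-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Every symmetric Newton polygon is the polygon of a principally polarized abelian variety in characteristic $p$, and the dimensions of the corresponding strata of $\cA_g$ were determined by Oort in \cite{Oort-CH} and \cite{Oort-strata}. It is an open problem, discussed in \cite{Oort-problems} and \cite{Pries-survey}, to decide which polygons occur for Jacobians of smooth curves. Since curves of genus $g$ have $3g-3$ moduli, one expects to find them in the strata of codimension less than $3g-3$.

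In this paper we prove this expectation asymptotically, in every characteristic, for polygons of $p$-rank $g-o(g)$. We reach codimension $3g-o(g)$, with an explicit error term which does not depend on $p$.

\subsection{Newton strata}
We work over $k=\overline{\FF}_p$. A \emph{symmetric Newton polygon} of dimension $g$ is a convex piecewise linear function $\xi:[0,2g]\to[0,g]$ with $\xi(0)=0$, integral break points and slopes in $[0,1]$, such that the slopes $s$ and $1-s$ have the same multiplicity. Its $p$-rank $f$ is the multiplicity of the slope $0$. We set
\[
h=h(\xi)=g-f,\qquad c=c(\xi)=\sum_{x=1}^{g}\lceil\xi(x)\rceil .
\]
The locus in $\cA_g$ where the polygon equals $\xi$ has pure codimension $c$ \cite{Oort-strata}. Hence every component of the corresponding locus $\cM_g[\xi]$ in the moduli stack of smooth curves has dimension at least $3g-3-c$. The difficulty is that $\cM_g[\xi]$ might be empty.

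Faber and van der Geer showed that all $p$-ranks occur for smooth curves \cite{FvdG}. Pries showed that every polygon with $h\le4$ occurs in every characteristic \cite{Pries-Oort}; for supersingular curves of genus $4$ see also \cite{KHS}. She also showed that, once a stratum has a component of the expected dimension, one can add slopes $0$ and $1$ to the polygon \cite{Pries-survey}. Particular polygons of much larger codimension are known to occur: supersingular ones in characteristic $2$ \cite{vdGvdV}, and those of certain cyclic covers of the line, under congruence conditions on $p$ \cite{LMPT}.

\subsection{The main result}

\begin{theorem}\label{Thm:main}
Let $p$ be any prime, and let $\xi$ be a symmetric Newton polygon of dimension $g$ such that
\[
c(\xi)\ \le\ 3g-90\,\bigl(h(\xi)+6\bigr).
\]
Then $\xi$ is the Newton polygon of a smooth curve of genus $g$ over $\overline{\FF}_p$. Moreover, $\cM_g[\xi]$ has an irreducible component of dimension exactly $3g-3-c(\xi)$.
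\end{theorem}

The second assertion forces $c\le3g-3$, so the coefficient $3$ cannot be improved. To our knowledge it had not been reached in any fixed characteristic. As an example, there is a smooth curve whose Jacobian has the polygon of the product of a supersingular abelian variety of dimension $h$ and an ordinary one as soon as $g\ge h^2/12+O(h)$; see Section~\ref{Sec:example}.

We do not obtain the whole range $c<3g-3$. In particular the theorem says nothing about polygons of small $p$-rank. No attempt was made to optimize the constant $90$.

\subsection{From polygons to matrices}
Attach $n$ supersingular elliptic tails to an ordinary curve $C$ at points $x_l$, and smooth the nodes. The Newton polygon of the result is governed by an $n\times n$ Hasse--Witt matrix. Its diagonal can be prescribed freely. To first approximation its other entries are the values $B(x_l,x_{l'})$ at $x_{l'}$ of the exact differential on $C$ with a double pole at $x_l$ (Proposition~\ref{Prop:tails}). When $C$ degenerates in turn, $B$ becomes a sum over paths in the dual graph (Proposition~\ref{Prop:paths}). These two statements are analogues in characteristic $p$ of the plumbing formulas for periods of Fay and Yamada \cite{Fay}, \cite{Yamada}, which were extended to arbitrary stable curves by Hu and Norton \cite{HN}.

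We read off the polygon by the Cayley--Hamilton method of \cite{Oort-CH}. This gives $c$ equations on the matrix. In Section~\ref{Sec:equations} we compute their leading terms, and we exhibit a family of matrices on which these are additive polynomials that can be solved by hand.

\subsection{Three equations for each handle}
It remains to prescribe $c$ entries of $B$ using a curve of genus about $c/3$. A handle raises the genus by one and has three parameters, namely its two ends and its width, so essentially none of them can be wasted. A handle changes $B$ by a product of two vectors, each of which moves on a curve. We divide the entries into blocks of size $3\times2$. The columns of such a block span a line in $\PP^2$, and a general line meets a plane curve of degree at least two in at least two points. For this reason two handles suffice for the six entries of a block. The construction is carried out in Section~\ref{Sec:construction}.

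\section{Equations for Newton strata}\label{Sec:equations}

From now on we fix $\xi$. The ordinary case is well known, so we assume $h\ge1$.

\subsection{The diagram of a polygon}
The map $(x,y)\mapsto(i,j)=(g-x+y,\,y)$ takes the graph of $\xi$ to a convex path from $(g,0)$ to $(0,g)$, symmetric about the diagonal. A slope $s$ of multiplicity $\mu$ becomes an edge with vector $\mu\cdot(s-1,s)$. The path leaves the first axis at $(h,0)$ and reaches the second at $(0,h)$.

Let $\Delta$ be the convex set of points of the positive quadrant which lie on or above this path. We set
\[
\lambda=\{(i,j)\in\ZZ^2 : i\ge j\ge0,\ (i,j)\notin\Delta\}.
\]
A vertex $(i,j)$ of $\Delta$ with $i\ge j$ will be called a \emph{corner}.

\begin{lemma}\label{Lem:diagram}\hfil
\begin{enumerate}
\item The set $\lambda$ has $c$ elements. Its $j$-th row consists of the $(i,j)$ with $j\le i<j+\ell_j$, where $h=\ell_0\ge\ell_1\ge\cdots$.
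\item The points of $\lambda$ on the line $i+j=m$ are the $(m-j,j)$ with $0\le j<j_m$, where $j_m\ge1$ for $m<h$ and $j_m=0$ for $m\ge h$.
\item Every corner has the form $(m-j_m,j_m)$, with $m\le h$ and $j_m\le m/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points of $\lambda$ correspond to the lattice points with $1\le x\le g$ and $0\le y<\xi(x)$. The rest of (1) holds because $\Delta$ is stable under adding vectors with nonnegative coordinates. The intersection of $\Delta$ with the line $i+j=m$ is either empty or a segment symmetric about the diagonal, and it reaches the axes exactly when $m\ge h$. A vertex of $\Delta$ is an end point of such a segment, with $m\le h$. This gives (2) and (3).
\end{proof}

\subsection{Cyclic Dieudonn\'e modules}
Let $L$ be an algebraically closed field containing $k$, and let $\sigma$ be the Frobenius of $W(L)$. We write $D=W(L)[F,V]$ for the Dieudonn\'e ring and $\hD$ for its completion at the ideal $(F,V)$. We use covariant Dieudonn\'e theory. If $M$ is the module of a $p$-divisible group, then $M^0=\hD\otimes_DM$ is the summand on which $F$ and $V$ are topologically nilpotent. It carries all the slopes other than $0$ and $1$.

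Every $P\in\hD$ has a unique expansion with Teichm\"uller coefficients
\[
P=\sum_{i,j\ge0}[c_{ij}]F^iV^j .
\]
Let $\Delta(P)$ be the convex hull of the quadrants $(i,j)+\mathbb{R}_{\ge0}^2$ with $c_{ij}\ne0$.

\begin{lemma}\label{Lem:polygon}
Suppose that the Newton polygon $\nu$ of $M$ is symmetric of dimension $g$, and that $M^0\simeq\hD/\hD P$. Then $\nu$ lies on or above $\xi$ if and only if $c_{ij}=0$ for all $(i,j)\in\lambda$. If, in addition, $c_{ij}\neq0$ at every corner, then $\nu=\xi$.
\end{lemma}

\begin{proof}
We claim that $\Delta(P)$ is the convex set associated with $\nu$. If $M^0=0$, then $P$ is a unit and this is clear. Otherwise we use the Cayley--Hamilton lemma, see \cite{Oort-CH} and \cite{LNV}, Section~5. It says that the annihilator in $D$ of a generator of $M^0$ is generated by an element
\[
\Psi=\sum_{r=0}^{d}a_rF^r+\sum_{r=1}^{d'}b_rV^r
\]
with $a_d$ and $b_{d'}$ units, and that $M^0$ has the Newton polygon of $\Psi$. In our coordinates this means that $\Delta(\Psi)$ is the convex set associated with $\nu$. Since $\hD\Psi=\hD P$, each of $P$ and $\Psi$ is a left multiple of the other. We have $\Delta(QP)\subset\Delta(P)$ for all $Q,P\in\hD$, and the claim follows.

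In particular $\Delta(P)$ is symmetric about the diagonal. It is therefore contained in $\Delta$ as soon as its vertices with $i\ge j$ are, and it contains $\Delta$ as soon as it contains the corners.
\end{proof}

\subsection{Leading terms near a superspecial group}\label{Sec:leading}
Let $N$ be the least multiple of $6$ which is greater than $h$, and let $n=2N$. We index the rows and columns of $n\times n$ matrices by \emph{labels} $l=(i,\pm)$ with $0\le i<N$, and we call $i$ the \emph{index} of $l$.

Fix a supersingular elliptic curve $E$ over $k$. Its Dieudonn\'e module has a generator $e$ with $Fe=Ve$. Let $R$ be a complete noetherian local $k$-algebra with algebraically closed residue field, and let $X$ be a deformation of $E[p^\infty]^n$ over $R$. By the description of the universal deformation in \cite{Zink}, Section~2.2, there is a matrix $H$ with entries in the maximal ideal of $R$ such that the display of $X$ is given by
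\[
Fe_l=e'_l+\sum_{l'}[H_{ll'}]e_{l'},\qquad V^{-1}e'_l=e_l .
\]
Thus $H$ is the Hasse--Witt matrix of $X$, in the basis $(e_l)$ of its Lie algebra. At a point $R\to L$, the module of $X$ is generated over $D$ by the entries of the column $\mathbf e=(e_l)$, with the relations
\begin{equation}\label{Eq:display}
(F-V)\,\mathbf e=[H]\,\mathbf e .
\end{equation}
Here $[H]$ is the matrix of Teichm\"uller representatives.

We shall use another set of generators. All nondegenerate hermitian forms of a given rank over $\FF_{p^2}$ are equivalent, so there is a matrix $U_0\in\mathrm{GL}_2(\FF_{p^2})$ with
\[
U_0^{\sigma}\,U_0^{t}=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Its first row $(f_+,f_-)$ is isotropic, so both of its entries are nonzero. We write $f_l=f_\pm$ for $l=(i,\pm)$. Let $U$ be the block diagonal matrix with $N$ blocks equal to $U_0$. We denote the two entries of index $i$ of the column $[U]\mathbf e$ by $u_i$ and $v_i$.

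For a commutative ring $A$, let $A\ser=\prod_{m\ge0}A^{\otimes(m+1)}$ be the ring of series in the monomials $a_0\partial a_1\cdots\partial a_m$. The symbol $\partial$ is not assumed to commute with $A$. Let $Q$ be an $n\times n$ matrix over $A$, and consider the system
\[
\partial\,\mathbf u=Q\,\mathbf u,\qquad \mathbf u=(u_0,v_0,\dots,u_{N-1},v_{N-1})^t .
\]
Suppose that $Q$ becomes invertible when we delete the row of $v_0$ and the column of $u_0$. The corresponding submatrix of $\partial-Q$ is then invertible over $A\ser$. Hence the equations other than the one for $\partial v_0$ express all the unknowns in terms of $u_0$. The remaining equation takes the form $P_Qu_0=0$, where $P_Q\in A\ser$ is the Schur complement of that submatrix. The formation of $P_Q$ commutes with ring homomorphisms.

\begin{definition}
Let $A$ be a perfect $k$-algebra. A matrix $T\in\mathrm{Mat}_n(A)$ is \emph{admissible} if $Q=U^\sigma TU^{-1}$ satisfies the condition above. In this case, for $i\ge j\ge0$, we define $\gamma_{ij}(T)\in A$ to be the image of the part of degree $i+j$ of $P_Q$ under the additive map
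\[
a_0\partial a_1\cdots\partial a_{i+j}\ \longmapsto\ \prod_{r=0}^{i+j}a_r^{\,p^{\min(r,\,2i-r)}} .
\]
If $A$ is a domain which is not perfect, we pass to its perfect closure.
\end{definition}

A ring and its perfect closure have the same spectrum, and we shall speak of zeros and of heights of ideals without distinguishing between the two. By a \emph{germ} we mean a power series ring $S=K[[s_1,\dots,s_d]]$ over an algebraically closed field $K\supset k$.

\begin{proposition}\label{Prop:leading}
Let $S$ be a germ, let $R=S[[\eps]]$, and let $X$ be a deformation of $E[p^\infty]^n$ over $R$ with
\[
H\equiv\kappa\,\eps^2\,T\pmod{\eps^3},
\]
where $\kappa\in k^*$ and $T\in\mathrm{Mat}_n(S)$ is admissible. Then there are elements $\Gamma_{ij}$ of the perfect closure of $R$, for $i\ge j\ge 0$, with the following properties.
\begin{enumerate}
\item The restriction of $\Gamma_{ij}$ to $\eps=0$ is $\pm\gamma_{ij}(T)$.
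\item At any point $R[1/\eps]\to L$, the module $M$ of $X$ satisfies $M^0\simeq\hD/\hD P$ for an element $P$ whose coefficient $c_{ij}$, for $i\ge j$, vanishes if and only if $\Gamma_{ij}$ does.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A$ be the perfect closure of $R$, and let $\delta=\kappa\eps^2$. Since $\sigma=\sigma^{-1}$ on $W(\FF_{p^2})$, we have $(F-V)[U]=[U]^\sigma(F-V)$. So \eqref{Eq:display} becomes $\partial\mathbf u=Q\mathbf u$, where
\[
\partial=[\delta]^{-1}(F-V),\qquad Q=[U]^\sigma\,[H/\delta]\,[U]^{-1}\in\mathrm{Mat}_n(W(A)).
\]
Modulo $p$ and at $\eps=0$ the matrix $Q$ reduces to $U^\sigma TU^{-1}$. Hence $P_Q\in W(A)\ser$ is defined, and $M^0\simeq\hD/\hD P$, where $P$ is the result of substituting $[\delta]^{-1}(F-V)$ for $\partial$.

We expand $P$ as a sum over words $w$ in the letters $F$ and $V$. Suppose that $w$ has length $m$, and let $d_r$ be the number of $F$'s minus the number of $V$'s among its first $r$ letters. Moving all scalars to the left, we see that $w$ contributes
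\[
\pm[\delta]^{-e(w)}\,a_w\,w,\qquad e(w)=\sum_{r=0}^{m-1}p^{d_r},
\]
where $a_w\in W(A)$ is the image of the part of degree $m$ of $P_Q$ under the map $a_0\partial\cdots\partial a_m\mapsto\prod\sigma^{d_r}(a_r)$.

Fix $i\ge j$. The element $c_{ij}$ is the Teichm\"uller digit of $p^j$ in the coefficient $a$ of $F^{i-j}$ in $P$. Modulo $p^{j+1}$, this coefficient involves only the words with $d_m=i-j$ which have at most $j$ letters $V$. Among these, the word $w_0=F^iV^j$ is the only one for which $e(w)$ is maximal. Indeed, for a given length, all the $d_r$ are largest when the $F$'s come first, and $e(F^{i-r}V^{j-r})$ is strictly decreasing in $r$.

It follows that $[\delta]^{e(w_0)}a$, taken modulo $p^{j+1}$, lies in $W_{j+1}(A)$. Its restriction to $\eps=0$ is that of $\pm p^ja_{w_0}$, which is $\pm p^j[\gamma_{ij}(T)]$. We take $\Gamma_{ij}=\delta^{e(w_0)}c_{ij}$.
\end{proof}

\subsection{A family with additive equations}\label{Sec:model}
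Let $\tau=(\tau_{ij})_{0\le i,j<N}$ be a symmetric matrix. Let $Q(\tau)$ be the matrix of the system
\begin{equation}\label{Eq:model}
\begin{aligned}
\partial u_i&=u_{i+1}\quad(i<N-1),\qquad \partial u_{N-1}=v_{N-1},\\
\partial v_i&=v_{i-1}+\sum_j\tau_{ij}u_j\quad(0\le i<N),
\end{aligned}
\end{equation}
where $v_{-1}=0$. The matrix $\Pi=U^\sigma U^t$ exchanges $u_i$ with $v_i$, and $\Pi Q(\tau)$ is symmetric. Thus
\[
T(\tau)=U^t\,\Pi Q(\tau)\,U
\]
is a symmetric matrix, and $U^\sigma T(\tau)U^{-1}=Q(\tau)$. If the labels $l$ and $l'$ have indices $i$ and $j$ with $|i-j|\ge2$, then
\begin{equation}\label{Eq:entries}
T(\tau)_{ll'}=f_lf_{l'}\,\tau_{ij}.
\end{equation}

The system \eqref{Eq:model} is solved successively for $u_1,\dots,u_{N-1},v_{N-1},\dots,v_0$. This shows that $T(\tau)$ is admissible, and that
\[
P_{Q(\tau)}=\partial^{2N}-\sum_{i,j}\partial^i\,\tau_{ij}\,\partial^j .
\]
Fix $m\le h$, and write $z_j=\tau_{m-j,j}$ for $0\le j\le m/2$. We obtain
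\[
G_{m,j}:=-\gamma_{m-j,j}\bigl(T(\tau)\bigr)=\sum_{r=0}^m\tau_{r,m-r}^{\,p^{\min(r,\,2m-2j-r)}} .
\]
This involves only the $z_r$. In particular,
\begin{equation}\label{Eq:first}
G_{m,0}=\sum_{r<m/2}\bigl(z_r^{p^r}+z_r^{p^{m-r}}\bigr)+z_{m/2}^{p^{m/2}},
\end{equation}
where the last term is absent if $m$ is odd. The sums for $G_{m,j}$ and $G_{m,j-1}$ differ only in the terms with $r>m-j$. For $1\le j\le m/2$ this gives
\begin{equation}\label{Eq:difference}
G_{m,j}-G_{m,j-1}=\bigl(\zeta_j-\zeta_j^{p^2}\bigr)^{p^{m-2j}},\qquad\text{where}\quad \zeta_j=\sum_{r<j}z_r^{p^r}.
\end{equation}

We call $(\lceil m/2\rceil,\lfloor m/2\rfloor)$ the \emph{middle point} of the line $i+j=m$. Given $\theta\in k$, we set $\theta_{ij}=\theta$ if $(i,j)=(m-j_m+1,\,j_m-1)$ for some $m$ with $1\le j_m\le m/2$, and $\theta_{ij}=0$ otherwise.

\begin{lemma}\label{Lem:solve}
Consider the equations $\gamma_{ij}(T(\tau))=0$, for $(i,j)\in\lambda$, on the entries $\tau_{ij}\in k$ with $i\ge j$.
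\begin{enumerate}
\item If the entries outside $\lambda$ are fixed, there are only finitely many solutions.
\item Let $\theta\notin\FF_{p^2}$. Set $\tau_{ij}=\theta_{ij}$ on $\lambda$, and give arbitrary values to the entries outside $\lambda$ which are not at middle points. Then the remaining entries can be chosen so that the equations hold and $\gamma_{ij}(T(\tau))\neq0$ at every corner.
\end{enumerate}
\end{lemma}

\begin{proof}
We can treat each line $i+j=m$ separately. For $m>h$ there is nothing to prove. For $m=h$ there is no equation, and by \eqref{Eq:first} we can choose the middle entry so that $G_{h,0}\ne0$.

Let $m<h$. By \eqref{Eq:difference} the equations say that $G_{m,0}=0$ and that $\zeta_j\in\FF_{p^2}$ for $1\le j<j_m$. The second condition leaves finitely many values for $z_0,\dots,z_{j_m-2}$. The first then leaves finitely many for $z_{j_m-1}$. This proves (1).

For (2), if $j_m>m/2$ then all the $z_j$ vanish, the equations hold, and there is no corner on the line. Otherwise the middle point is outside $\lambda$, and we choose its entry so that $G_{m,0}=0$. We have $\zeta_j=0$ for $j<j_m$, while $\zeta_{j_m}=\theta^{p^{j_m-1}}\notin\FF_{p^2}$. So the equations hold and $G_{m,j_m}\ne0$. We conclude by Lemma~\ref{Lem:diagram}(3).
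\end{proof}

\subsection{Adapted matrices}
Our curves will realize the matrices $T(\tau)$ only approximately. The following property survives the approximation.

\begin{definition}
A symmetric matrix $T$ over a germ $S$ is \emph{adapted} if it is admissible, if the $c$ elements $\gamma_{ij}(T)$ with $(i,j)\in\lambda$ generate a proper ideal of height $c$, and if $\gamma_{ij}(T)$ is a unit at every corner.
\end{definition}

\begin{lemma}\label{Lem:persist}
Let $S$ be a germ and $R=S[[\eps]]$.
\begin{enumerate}
\item Suppose that the restrictions to $\eps=0$ of $\Gamma_1,\dots,\Gamma_c\in R$ generate a proper ideal of height $c$. Then every prime $\mathfrak p$ minimal over $(\Gamma_1,\dots,\Gamma_c)$ has height $c$ and does not contain $\eps$.
\item Suppose that $T$ is a symmetric matrix over $R$ whose restriction to $\eps=0$ is adapted. Then there is a $k$-homomorphism from $R[1/\eps]$ to a germ $S'$ such that the image of $T$ is adapted.
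\end{enumerate}
\end{lemma}

\begin{proof}
The ideal $(\Gamma_1,\dots,\Gamma_c,\eps)$ has height $c+1$, so its generators are part of a system of parameters of the regular local ring $R$. This gives (1).

For (2), apply (1) to suitable powers of the $\gamma_{ij}(T)$ with $(i,j)\in\lambda$. The completion of $R_{\mathfrak p}$ is a power series ring in $c$ variables over a field, and these elements generate an ideal of height $c$ in it. We obtain $S'$ by extending the coefficient field to its algebraic closure. The other conditions hold because units of $R$ remain units in $S'$.
\end{proof}

\section{Exact differentials and gluing}\label{Sec:gluing}

\subsection{The pairing on an ordinary curve}
Let $C$ be a smooth proper curve over an algebraically closed field of characteristic $p$, not necessarily connected. We write $\cC$ for the Cartier operator; its kernel on rational forms consists of the exact forms. Assume that $C$ is \emph{ordinary}, that is, $\cC$ is bijective on $\mathrm H^0(C,\omega)$.

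By a \emph{marked point} we shall always mean a point $x$ together with a nonzero tangent vector. Let $z$ be a local coordinate for which this vector is $\partial/\partial z$. The operator $\cC$ maps $\mathrm H^0(\omega(2x))$ to $\mathrm H^0(\omega(x))=\mathrm H^0(\omega)$. So there is a unique exact form $\eta_x$ which has polar part $dz/z^2$ at $x$ and is regular elsewhere. If $x'$ is another marked point, we let $B(x,x')$ be the value of $\eta_x$ on the tangent vector at $x'$. It is linear in each tangent vector, and it vanishes if the points lie on different components. On $\PP^1$, with tangent vectors $\partial/\partial z$, we have
\[
B(x,x')=(x-x')^{-2}.
\]

\begin{lemma}
We have $B(x,x')=B(x',x)$.
\end{lemma}

\begin{proof}
Write $\eta_x=d\phi$. At each point the Laurent series of $\phi$ is the sum of a $p$-th power and a power series, with the additional term $-1/z$ at $x$. A $p$-th power times the exact form $\eta_{x'}$ is exact, and so has no residue. The residue theorem for $\phi\,\eta_{x'}$ therefore reads $-B(x',x)+B(x,x')=0$.
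\end{proof}

The same definition applies to a family of nodal curves over a local ring, with sections in the smooth locus, provided that the normalization of the closed fiber is ordinary. Indeed, the linearized Cartier operator is then an isomorphism on the global sections of the dualizing sheaf. All smooth fibers of such a family are ordinary, and $B(x,x')$ is a regular function on the part of the base where the sections $x$ and $x'$ are disjoint.

\subsection{Gluing ordinary curves}
Let $S$ be a germ. Suppose given smooth connected ordinary curves over $S$, and glue them in pairs of marked points to obtain a nodal curve. For each node $e$ choose an element $t_e\in S[[\eps]]$ which is a unit times $\eps^{d_e}$, with $d_e\ge1$. By the deformation theory of nodal curves \cite{DM}, there is a deformation $C$ over $S[[\eps]]$ with local equation $zw=t_e$ at $e$, where $\partial/\partial z$ and $\partial/\partial w$ reduce to the given tangent vectors. We call it a \emph{smoothing with parameters $t_e$}. We give the edge $e$ of the dual graph the length $d_e$.

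\begin{proposition}\label{Prop:paths}
Let $x$ and $x'$ be marked points of $C$ which lie, for $\eps=0$, on two components at distance $d>0$ in the dual graph. Then
\[
B(x,x')\equiv\sum\ \prod_{r=1}^{m}(-t_{e_r})\prod_{r=0}^{m}B_{Y_r}(y_r,y'_r)\pmod{\eps^{d+1}}.
\]
The sum is over the paths $Y_0,e_1,Y_1,\dots,e_m,Y_m$ of length $d$ between the two components. The points $y_r$ and $y'_r$ are those where the path enters and leaves $Y_r$, with $y_0=x$ and $y'_m=x'$.
\end{proposition}

\begin{proof}
We use the norms $|\cdot|_Y$ of Appendix~\ref{Sec:norms}, and write $\eta=\eta_x$. We may assume that $C$ is connected. Let $d(Y)$ be the distance from $Y_0$ to $Y$. We claim that $|\eta|_Y\le|\eps|^{d(Y)}$ for all $Y$.

If not, consider the components for which the ratio $|\eta|_Y/|\eps|^{d(Y)}$ is maximal, and choose one with $d(Y)$ minimal. For every edge $e$ joining $Y$ to a component $Y'$ we then have $|t_e|\,|\eta|_{Y'}<|\eta|_Y$. Rescale $\eta$ to have norm $1$ on $Y$. By Lemma~\ref{Lem:node} its reduction has no pole at the nodes. If $Y=Y_0$ it has no pole at $x$ either, because $|\eta|_{Y_0}>1$. It is thus a nonzero regular exact form on the ordinary curve $Y$, which is impossible.

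Let $\eta_Y$ be the reduction of $\eps^{-d(Y)}\eta$ on $Y$. It is exact, so it is determined by its polar parts. By the claim and Lemma~\ref{Lem:node}, it can have a pole at a node $e$ only if the other component $Y'$ through $e$ satisfies $d(Y')+d_e=d(Y)$. In that case $\eta_{Y'}$ is regular at $e$, and the polar part of $\eta_Y$ is $dw/w^2$ times the value of $-\eps^{-d_e}t_e\,\eta_{Y'}$ at $e$. Finally, $\eta_{Y_0}$ is the form $\eta_x$ of the curve $Y_0$. The formula follows by induction on $d(Y)$.
\end{proof}

\subsection{Supersingular tails}

\begin{proposition}\label{Prop:tails}
Let $C$ be a smooth connected ordinary curve of genus $g_0$ over a germ $S$, with $n$ disjoint marked points $x_l$. Let $T$ be a symmetric matrix over $S$ such that $T_{ll'}=B(x_l,x_{l'})$ for $l\ne l'$. Then there is a curve of compact type and of genus $g_0+n$ over $R=S[[\eps]]$, smooth over $R[1/\eps]$, with the following property. The $p$-divisible group of its Jacobian is a successive extension of a multiplicative group, a deformation $X$ of $E[p^\infty]^n$, and an \'etale group, and the matrix of $X$ satisfies
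\[
H\equiv\kappa\,\eps^2\,T\pmod{\eps^3}
\]
for a constant $\kappa\in k^*$.
\end{proposition}

\begin{proof}
{\sc Step 1: the constant.}
Let $\varphi$ be the regular form on $E$ dual to $e$. Let $w$ be a coordinate at the origin such that $\varphi$ and $dw$ agree at that point. Let $\psi$ be a form on $E$ whose only polar part is $dw/w^2$. The classes of $\varphi$ and $\psi$ are a basis of $\mathrm H^1_{\mathrm{dR}}(E)$, and the Cartier operator maps this space onto $\mathrm H^0(E,\omega)$. Since $\cC\varphi=0$, we have $\cC\psi=\kappa^{1/p}\varphi$ for some $\kappa\in k^*$ which does not depend on the choice of $\psi$.

{\sc Step 2: the family.}
Attach a copy $E_l$ of $E$, by its origin, at each $x_l$. Let $R_0$ be the universal deformation ring of the closed fiber, and let $zw=t_l$ be the equations of the nodes. Over $R_0$, let $X$ be the connected part of the $p$-divisible group of the Jacobian, divided by its multiplicative part. It is a deformation of $E[p^\infty]^n$, and so has a matrix $H$.

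On the locus where all the $t_l$ vanish, $X$ is the product of the groups of the tails. There $H_{ll}$ agrees to first order with the Hasse invariant of $E_l$, which has a simple zero by Igusa's theorem. Hence the $t_l$ and the $H_{ll}$ are part of a regular system of parameters of $R_0$. They are killed by the homomorphism $R_0\to S$ which classifies our nodal curve. We can therefore lift it to a homomorphism $R_0\to R$ with any prescribed values in $\eps R$ for these parameters. We do this so that
\[
H_{ll}=\kappa\,\eps^2\,T_{ll},
\]
and so that each node has the equation $zw=\eps$, after $z$ and $w$ have been rescaled to match the given tangent vectors.

Let $\omega_l$ be the regular forms on the family which make up the basis of the cotangent space of $X$ dual to $(e_l)$. For $\eps=0$ the deformation $X$ is trivial, so $\omega_l$ restricts to $\varphi$ on $E_l$ and to zero on the other components. We now pass to the valuation ring of Appendix~\ref{Sec:norms}. Since the Cartier operator is dual to the Hasse--Witt operator, we have
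\begin{equation}\label{Eq:cartier}
\cC\omega_{l'}=\sum_lH_{ll'}^{1/p}\,\omega_l .
\end{equation}
Put $\mu=\max|H_{ll'}|$, so that $\mu<1$. We write $o(r)$ for a term of norm less than $r$.

{\sc Step 3: the forms on $C$.}
Let $\nu=\max_l|\omega_l|_C$, so that $0<\nu<1$. By \eqref{Eq:cartier} we have $|\cC\omega_l|_C<\nu<\nu^{1/p}$. Suppose that $\nu>|\eps|$, and rescale a form $\omega_l$ attaining the maximum to have norm $1$ on $C$. Its reduction is nonzero and killed by $\cC$, and it is regular by Lemma~\ref{Lem:node}. This is impossible, so $\nu\le|\eps|$.

It follows in the same way that the reduction of $\omega_{l'}/\eps$ on $C$ is exact. By Lemma~\ref{Lem:node} its only polar part is $-dz/z^2$ at $x_{l'}$. Hence it is $-\eta_{x_{l'}}$. Apply Lemma~\ref{Lem:node} again, now from $C$ to the tails. All the polar coefficients of $\omega_{l'}$ on $E_l$ have absolute value at most $|\eps|^2$, and for $l\ne l'$ the polar part is
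\[
\eps^2\,T_{ll'}\,dw/w^2+o(|\eps|^2).
\]

{\sc Step 4: the forms on the tails.}
Fix $l\ne l'$, and choose a section through a point of $E_l$ other than the node. There is a scalar $a$ with $|a|<1$ such that $\omega=\omega_{l'}-a\omega_l$ vanishes along this section. The polar part of $\omega$ on $E_l$ is given by the same expression as that of $\omega_{l'}$. A nonzero regular form on $E$ has no zero, so $|\omega|_{E_l}\le|\eps|^2$. Hence $\omega/\eps^2$ reduces on $E_l$ to $T_{ll'}\psi$ plus a multiple of $\varphi$.

We compute $\cC\omega_{l'}=\cC\omega+a^{1/p}\cC\omega_l$ on $E_l$, using \eqref{Eq:cartier} for the first and last terms. This gives
\[
H_{ll'}=\kappa\,\eps^2\,T_{ll'}+o\bigl(\max(\mu,|\eps|^2)\bigr).
\]
The same holds on the diagonal by construction. It follows that $\mu\le|\eps|^2$, and then that $H-\kappa\eps^2T$ has entries of absolute value less than $|\eps|^2$. As these entries lie in $R$, they are divisible by $\eps^3$.
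\end{proof}

\section{The construction}\label{Sec:construction}

\subsection{Blocks and handles}\label{Sec:blocks}
We partition the set of indices $\{0,\dots,N-1\}$ into consecutive intervals in three ways: into \emph{pairs} $J$, into \emph{triples} $I$, and into \emph{sextets}. We say that $(i,j)$ is \emph{near} if $i$ and $j$ lie in the same sextet or $|i-j|=1$, and \emph{far} otherwise. Middle points are near.

A \emph{block} is a product $I\times J$ which meets $\lambda$, where $I$ lies in a later sextet than $J$. The blocks are disjoint, and they cover the far points of $\lambda$. Let $\beta$ be their number.

\begin{lemma}\label{Lem:count}
We have $2\beta\le(c+h)/3$.
\end{lemma}

\begin{proof}
Fix $J=\{2b,2b+1\}$. If $\{3a,3a+1,3a+2\}\times J$ is a block, then $(3a,2b)\in\lambda$, and so $2b+2\le3a<2b+\ell_{2b}$. There are at most $\ell_{2b}/3$ such values of $a$. The sequence $\ell_j$ is nonincreasing, with sum $c$ and first term $h$, so $\sum_b\ell_{2b}\le(c+h)/2$.
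\end{proof}

For each triple $I$ take a projective line $Y_I$ over $k$ with three distinct finite points $x_i^I$, for $i\in I$. We mark them with the vectors $b_i\,\partial/\partial z$, where the $b_i\in k^*$ will be chosen below. For each pair $J$ take a projective line $Y_J$ with two distinct finite points $x_j^J$, marked with $\partial/\partial z$. The other finite points of these lines will be called \emph{free}, and are marked with $\partial/\partial z$. For free points $y\in Y_I$ and $y'\in Y_J$ we set
\[
\rho_I(y)=\Bigl(\frac{b_i}{(y-x_i^I)^2}\Bigr)_{i\in I}\in k^I,\qquad
\rho_J(y')=\Bigl(\frac{1}{(y'-x_j^J)^2}\Bigr)_{j\in J}\in k^J .
\]
The entries of these vectors are $B(x_i^I,y)$ and $B(x_j^J,y')$.

A \emph{handle} on the block $I\times J$ consists of free points $y\in Y_I$ and $y'\in Y_J$, its \emph{ends}, together with a scalar $w\in k^*$. Its \emph{matrix} is $w\,\rho_I(y)\otimes\rho_J(y')$.

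\begin{lemma}\label{Lem:handles}
Suppose given, for each block $\alpha=I\times J$, a matrix $M_\alpha\in k^I\otimes k^J$ all of whose $2\times2$ minors are nonzero. Suppose that distinct blocks with the same $I$ have distinct column spaces. Then we can choose the $b_i$, and two handles on each block $\alpha$, so that
\begin{enumerate}
\item the matrices of the two handles add up to $M_\alpha$;
\item only finitely many pairs of handles have this sum;
\item the ends of all the $2\beta$ handles are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the triples $I$ one at a time. Let $\Sigma\subset\PP(k^I)$ be the image of the free points under $\rho_I$ when all $b_i=1$. It is contained in the standard torus. Its closure is an irreducible curve which is not a line, since the three entries of $\rho_I$ have different poles. For arbitrary $b=(b_i)_{i\in I}$ the image is the translate $b\Sigma$.

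For $\alpha=I\times J$, let $L_\alpha\subset\PP(k^I)$ be the line spanned by the columns of $M_\alpha$. All three coefficients of its equation are nonzero, and the torus acts transitively on such lines. A general line is transverse to a reduced plane curve. So, for general $b$, the curve $b\Sigma$ meets each $L_\alpha$ in at least two distinct points. Also, for general $b$, it avoids any finite set of points given in advance.

Choose two points $[\rho_I(y_1)]$ and $[\rho_I(y_2)]$ of $b\Sigma\cap L_\alpha$. We have
\[
M_\alpha=\rho_I(y_1)\otimes q_1+\rho_I(y_2)\otimes q_2
\]
for a unique basis $q_1,q_2$ of $k^J$. The point $[q_1]\in\PP(k^J)$ determines $[\rho_I(y_2)]$, which is the image under $M_\alpha$ of the annihilator of $q_1$. Likewise $[q_2]$ determines $[\rho_I(y_1)]$. By making $b\Sigma$ avoid finitely many points of $L_\alpha$, we can therefore keep $[q_1]$ and $[q_2]$ out of any given finite set.

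The points $[\rho_J(y')]$, with $y'$ free, fill all but a finite subset of $\PP(k^J)$. So we can arrange that $q_r=w_r\rho_J(y'_r)$ for $r=1,2$, where $y'_1$ and $y'_2$ are free and were not used for an earlier triple. They are distinct, since $q_1$ and $q_2$ are independent. We also make $b\Sigma$ avoid the points where two of the lines $L_\alpha$ meet, so that all the ends on $Y_I$ are distinct. This gives (1) and (3).

For any pair of handles with sum $M_\alpha$, the vectors $\rho_I(y_1)$ and $\rho_I(y_2)$ are a basis of the column space. This leaves finitely many possibilities for the $y_r$. These determine the $q_r$, and there are finitely many $(y'_r,w_r)$ with $q_r=w_r\rho_J(y'_r)$. This gives (2).
\end{proof}

\subsection{An adapted matrix}
Choose general elements $a_0,\dots,a_{N-1}$ of $k$. Every minor of the array $(a_i-a_j)^{-2}$ with disjoint sets of rows and columns is nonzero. Indeed, it is a nonzero rational function of the $a_i$, as one sees by induction from its double pole along $a_i=a_j$. Hence the matrices
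\[
M_\alpha=\bigl(\theta_{ij}-(a_i-a_j)^{-2}\bigr)_{(i,j)\in\alpha}
\]
satisfy the hypotheses of Lemma~\ref{Lem:handles} when $\theta=0$. These hypotheses are open conditions, so they hold for some $\theta\notin\FF_{p^2}$. We fix such a $\theta$, and choose the $b_i$ and the handles as in the lemma.

Let $S$ be the germ over $k$ whose variables are the displacements of the $6\beta$ parameters $(y_e,y'_e,w_e)$ of the handles $e$, together with one variable $s_{ij}$ for each near point of $\lambda$. We define a symmetric matrix $\tau$ over $S$ by the following rules, for $i\ge j$.
\begin{itemize}
\item If $(i,j)$ is far, then
\begin{equation}\label{Eq:tau}
\tau_{ij}=(a_i-a_j)^{-2}+\sum_ew_e\,\rho_I(y_e)_i\,\rho_J(y'_e)_j .
\end{equation}
The sum is over the handles on the block $I\times J$ which contains $(i,j)$, and is empty if there is no such block.
\item If $(i,j)\in\lambda$ is near, then $\tau_{ij}=\theta_{ij}+s_{ij}$.
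\item If $(i,j)\notin\lambda$ is near, then $\tau_{ij}$ is a constant. It is zero unless $(i,j)$ is a middle point.
\end{itemize}
At the closed point we have $\tau_{ij}=\theta_{ij}$ on all of $\lambda$. We choose the constants at the middle points by applying Lemma~\ref{Lem:solve}(2) there.

\begin{lemma}\label{Lem:adapted}
The matrix $T(\tau)$ over $S$ is adapted.
\end{lemma}

\begin{proof}
It is admissible, and by Lemma~\ref{Lem:solve}(2) only the height remains to be checked. Let $d=\dim S$. Consider the following $d$ functions: the $s_{ij}$ and, for each block $\alpha$, the six entries of the difference between $M_\alpha$ and the sum of the matrices of its two handles. By Lemma~\ref{Lem:handles} they are a system of parameters of $S$.

Exactly $c$ of them are the $\tau_{ij}-\theta_{ij}$ with $(i,j)\in\lambda$. Where the other $d-c$ vanish, the entries of $\tau$ outside $\lambda$ are constant. By Lemma~\ref{Lem:solve}(1), these $d-c$ functions and the $\gamma_{ij}(T(\tau))$ with $(i,j)\in\lambda$ have only the closed point as a common zero. So the latter generate an ideal of height $c$.
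\end{proof}

\subsection{The ordinary curve}

\begin{proposition}\label{Prop:ordinary}
For every integer $g_0\ge2\beta+\frac{53}{2}N$ there exist a germ, a smooth connected ordinary curve of genus $g_0$ over it with $n$ disjoint marked points $x_l$, and an adapted matrix $T$ such that $T_{ll'}=B(x_l,x_{l'})$ for all $l\ne l'$.
\end{proposition}

\begin{proof}
We call a pair of distinct labels near or far according to its pair of indices. There are $\binom{12}{2}=66$ near pairs in each sextet, and $4$ between consecutive sextets. So there are at most $70N/6$ near pairs.

{\sc Step 1: the far entries.}
For each handle $e$, glue $y_e\in Y_I$ to $y'_e\in Y_J$. By Lemma~\ref{Lem:handles}(3) this gives a nodal curve over $S$. Take a smoothing with parameters $t_e=-\eps^2w_e$. Let $C_1$ be its disjoint union with one more projective line $Y_*$, on which we mark the points $a_0,\dots,a_{N-1}$ with the vectors $\partial/\partial z$.

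Each index $i$ now has three marked points in the fiber $\eps=0$: one on some $Y_I$, one on some $Y_J$, and one on $Y_*$. Lift each of them to two marked points of $C_1$ which are disjoint where $\eps\ne0$, and give these the labels $(i,+)$ and $(i,-)$. Then, over $S[[\eps]][1/\eps]$, multiply the tangent vector at a point with label $l$ by $f_l$ if the point is on $Y_*$, and by $f_l/\eps$ otherwise. For $l\ne l'$ set
\[
A_{ll'}=\sum B(x,x')\ \in S[[\eps]][1/\eps],
\]
where $x$ and $x'$ run over the points with labels $l$ and $l'$ respectively.

Suppose that $l,l'$ is a far pair, with indices $i>j$. The two points on $Y_*$ contribute $f_lf_{l'}(a_i-a_j)^{-2}$ modulo $\eps$. No other line carries both labels. The only nodes joining a line which carries $l$ to a line which carries $l'$ come from the handles on the block containing $(i,j)$. By Proposition~\ref{Prop:paths}, together with \eqref{Eq:tau} and \eqref{Eq:entries}, the element $A_{ll'}$ lies in $S[[\eps]]$ and
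\[
A_{ll'}\equiv f_lf_{l'}\,\tau_{ij}=T(\tau)_{ll'}\pmod\eps .
\]

Let $T_1$ be the symmetric matrix which agrees with $A$ on far pairs, and with $T(\tau)$ on near pairs and on the diagonal. It reduces to $T(\tau)$ modulo $\eps$. By Lemmas~\ref{Lem:adapted} and \ref{Lem:persist}(2), there is a homomorphism from $S[[\eps]][1/\eps]$ to a germ $S_1$ over which $T_1$ is adapted. Over $S_1$ the curve $C_1$ is smooth and ordinary, and its $3n$ marked points are disjoint.

{\sc Step 2: the near entries.}
We now work over $S_1$, with a new variable $\eps$. For each label $l$ take a projective line $Z_l$, and let $x_l$ be its point at infinity, marked so that $\eta_{x_l}=dz$. Then $B(x_l,y)=1$ for every finite point $y$ marked with $\partial/\partial z$. Using distinct finite points of the lines $Z_l$, we make the following gluings.
\begin{itemize}
\item We glue $Z_l$ to $C_1$ at the three points with label $l$, with parameters $\eps$.
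\item For each near pair we write $(T_1)_{ll'}-A_{ll'}=w+w'$, where $w$ and $w'$ are units of $S_1$. We glue $Z_l$ to $Z_{l'}$ twice, with parameters $-\eps^2w$ and $-\eps^2w'$.
\item We attach any number $g'\ge0$ of ordinary elliptic tails to one of the $Z_l$, with parameters $\eps$.
\end{itemize}
The resulting nodal curve is connected, because every $Z_l$ meets $Y_*$ and every component of $C_1$ meets some $Z_l$. Let $C_2$ be a smoothing with these parameters, and lift the marked points $x_l$ to it.

Any two of the lines $Z_l$ are at distance $2$. The shortest paths from $Z_l$ to $Z_{l'}$ either cross one component of $C_1$ or consist of one edge of the second kind. By Proposition~\ref{Prop:paths},
\[
B(x_l,x_{l'})\equiv\eps^2\,(T_1)_{ll'}\pmod{\eps^3}
\]
for all $l\ne l'$. Multiply the tangent vectors at the $x_l$ by $1/\eps$. Let $T$ be the matrix with the resulting entries $B(x_l,x_{l'})$ off the diagonal, and with the diagonal of $T_1$. It reduces to $T_1$ modulo $\eps$. By Lemma~\ref{Lem:persist}(2) we obtain a germ over which $C_2$ is smooth and ordinary, and $T$ is adapted.

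{\sc Step 3: the genus.}
Apart from the elliptic tails, $C_2$ was assembled from $N/3+N/2+1+2N$ projective lines, using at most $2\beta+6N+140N/6$ nodes. So for $g'=0$ its genus is at most
\[
2\beta+6N+\frac{140N}{6}-\frac{5N}{6}-2N=2\beta+\frac{53}{2}N .
\]
Every larger genus is obtained by increasing $g'$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
The hypothesis says that $g\ge c/3+30(h+6)$. By Lemma~\ref{Lem:count}, and since $N\le h+6$, we have
\[
2\beta+\frac{53}{2}N+n\ \le\ \frac{c+h}{3}+\frac{57}{2}(h+6)\ \le\ g .
\]
So Proposition~\ref{Prop:ordinary} applies with $g_0=g-n$. From the resulting curve and adapted matrix $T$, Proposition~\ref{Prop:tails} produces a curve of genus $g$ over a ring $R=S[[\eps]]$, smooth where $\eps\ne0$.

Let $\Gamma_{ij}$ be the functions given by Proposition~\ref{Prop:leading}. Those at the corners are units. Let $\mathfrak p$ be a prime minimal over the $\Gamma_{ij}$ with $(i,j)\in\lambda$. By Lemma~\ref{Lem:persist}(1) it has height $c$ and does not contain $\eps$. Thus the fiber at $\mathfrak p$ is a smooth curve, and by Lemma~\ref{Lem:polygon} its Newton polygon is $\xi$. It follows that the locally closed substack $\cM_g[\xi]$ is not empty, and so it has a point over $k$.

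Let $Z$ be a component of $\cM_g[\xi]$ which contains the image of $\mathfrak p$. We know that its codimension is at most $c$. By Lemma~\ref{Lem:polygon}, the locus in $\operatorname{Spec}R_{\mathfrak p}$ where the polygon lies on or above $\xi$ is the closed point, which has codimension $c$. Newton polygons rise under specialization, so this point is the entire inverse image of the closure of $Z$. Since $\cM_g$ is smooth, every component of the inverse image of an irreducible closed substack has codimension at most that of the substack. Hence $Z$ has codimension exactly $c$.
\end{proof}

\section{Examples}\label{Sec:example}

\subsection{Adding ordinary slopes}
Let $\nu$ be a symmetric polygon of dimension $h$ and $p$-rank $0$. For $g\ge h$, let $\nu_g$ be obtained from it by adding the slopes $0$ and $1$, each with multiplicity $g-h$. Then $c(\nu_g)=c(\nu)$. Theorem~\ref{Thm:main} determines, up to an error linear in $h$, the genus from which the stratum of $\nu_g$ is met properly.

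\begin{corollary}
Let $g_p(\nu)$ be the least $g\ge2$ for which $\cM_g[\nu_g]$ has a component of dimension $3g-3-c(\nu)$ in characteristic $p$. For every prime $p$ we have
\[
\frac{c(\nu)}3+1\ \le\ g_p(\nu)\ \le\ \Bigl\lceil\frac{c(\nu)}3\Bigr\rceil+30(h+6).
\]
\end{corollary}

If $\nu$ is supersingular, then $c(\nu)=\sum_{x=1}^h\lceil x/2\rceil=\lfloor(h+1)^2/4\rfloor$, and so
\[
g_p(\nu)=\frac{h^2}{12}+O(h),
\]
uniformly in $p$. This is also the largest value of $c$ for a given $h$. Hence \emph{all} symmetric polygons of $p$-rank $g-h$ occur for smooth curves, in every characteristic, once $g\ge(h+1)^2/12+30(h+6)$.

\subsection{Slopes bounded below}
Suppose that all nonzero slopes of $\xi$ are at least $s$. Then $c\ge sh^2/2$. If $c\le3g$, this gives $h\le\sqrt{6g/s}$. So the conclusion of Theorem~\ref{Thm:main} holds whenever
\[
c(\xi)\ \le\ 3g-90\sqrt{6g/s}-540 .
\]
The right hand side is $3g-o(g)$ as soon as $sg$ tends to infinity.

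\appendix
\section{Differentials on a degenerating curve}\label{Sec:norms}

\subsection{Norms and reductions}
Let $S$ be a germ, and consider a nodal curve over $S[[\eps]]$ which is smooth where $\eps\ne0$, and whose components for $\eps=0$ are smooth. Give the fraction field of $S[[\eps]]$ the $\eps$-adic absolute value, and let $\cO$ be the valuation ring of its completed algebraic closure. The ring $\cO$ is perfect, and its residue field contains $S$. An element of $S[[\eps]]$ is divisible by $\eps^{d+1}$ if and only if its absolute value is less than $|\eps|^d$. We pull the curve back to $\cO$.

Let $\eta$ be a rational form on the generic fiber, and let $Y$ be a component of the special fiber. The local ring at the generic point of $Y$ is a valuation ring with the same value group as $\cO$. It defines a norm $|\eta|_Y$. If $|\eta|_Y\le1$, then $\eta$ has a \emph{reduction}, which is a rational form on $Y$. The reduction can have poles only at the nodes and at the specializations of the poles of $\eta$.

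On the smooth locus over $\cO$ the Cartier operator preserves regular forms and commutes with reduction, and $\cC(a\eta)=a^{1/p}\cC\eta$ for scalars $a$. Hence $|\cC\eta|_Y\le|\eta|_Y^{1/p}$, and the reduction of an exact form is exact.

\subsection{Crossing a node}
Consider a node with equation $zw=t$, where $z$ is a coordinate on the component $Y$ and $w$ is a coordinate on the component $Y'$. The points of the generic fiber which specialize to the node form the annulus $|t|<|z|<1$. If $\eta$ has no pole there, it has an expansion
\begin{equation}\label{Eq:laurent}
\eta=\sum_{r\in\ZZ}a_rz^r\,\frac{dz}{z}=-\sum_{r\in\ZZ}a_rt^rw^{-r}\,\frac{dw}{w}.
\end{equation}
We have $|a_r|\le|\eta|_Y$ for all $r$. If $|\eta|_Y\le1$, the first series reduces to the Laurent expansion at the node of the reduction of $\eta$ on $Y$. The same holds for the second series and $Y'$; see \cite{BL}, Sections~2 and~3. We call the terms with $r\ge0$ in the second series the \emph{polar part} of $\eta$ on $Y'$ at the node.

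\begin{lemma}\label{Lem:node}
Suppose that $\eta$ is exact and has no pole on the annulus, or that $\eta$ is regular on the whole generic fiber and the node is separating. Let $b\ne0$ be a scalar with $|\eta|_Y\le|b|$.
\begin{enumerate}
\item The coefficients of the polar part of $\eta$ on $Y'$ have absolute value at most $|tb|$.
\item Suppose that the reduction of $\eta/b$ on $Y$ is regular at the node, and let $a\in\cO$ lift its value on $\partial/\partial z$. Then the polar part of $\eta$ on $Y'$ is $-tba\,dw/w^2$, up to terms whose coefficients have absolute value less than $|tb|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $a_0=0$ in \eqref{Eq:laurent}. In the first case this holds because $\eta$ is exact. In the second it follows from the residue theorem, applied to the part of the curve on one side of the annulus. For $r\ge1$ we have $|a_rt^r|\le|b|\,|t|^r$, and $a_1/b$ has the same reduction as $a$. Both statements follow.
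\end{proof}

\end{document}
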